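\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dlog}{dlog}
\def\qed{\hfill$\Box$\par\medskip}

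\title{Hodge index inequalities for tensor product multiplicities of the classical Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tensor product multiplicities are asymptotically log-concave in the highest weights, but Okounkov's conjecture that they are exactly log-concave is false for $GL(n)$, and for the symplectic group even their support has holes. We prove an exact inequality, of Hodge index type, that survives these failures. It involves all the highest weights simultaneously, and it holds without restriction for $gl(n)$, $sp(2n)$ and $so(2n+1)$. It gives Okounkov's inequality in root directions with an explicit correction term, shows that symplectic and orthogonal multiplicities are unimodal and without gaps along the lines $\lambda+2\Z\eps_i$, and yields a sharp Poincar\'e inequality for oscillating tableaux weighted by multiplicities. The proof shows that a certain algebra of Casimir operators is simple, and then applies Mochizuki's Bogomolov-Gieseker inequality to the Gaudin Hamiltonians of two moving points. The main inequality is extended to $so(2n)$ and $O(2n)$ under a condition on the last parts of the highest weights.
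\end{abstract}

\section{Introduction}

Let $\g$ be one of the complex Lie algebras $gl(n)$, $sp(2n)$, $so(2n+1)$ or $so(2n)$, and let $V$ be its defining representation. We write weights in the usual basis $\eps_1,\ldots,\eps_n$, and $V_\lambda$ denotes the finite dimensional irreducible representation of dominant integral highest weight $\lambda=(\lambda_1,\ldots,\lambda_n)$. Spin representations are allowed. For a sequence $\Lambda=(\lambda^1,\ldots,\lambda^m)$ of weights we put
\begin{equation}
 c(\Lambda)=\dim\,(V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^m})^{\g}\,,
\end{equation}
with $c(\Lambda)=0$ if some $\lambda^j$ is not dominant. For $m=3$ these are the structure constants of the characters of the classical groups, and for $gl(n)$ they are the Littlewood-Richardson coefficients.

The characters have parallel descriptions in all four cases by determinants, lattice paths and tableaux. These are set out, and extended to factorial characters, by Hamel and King~\cite{HK}. Such models identify what the coefficients count. Our concern is with a question that they leave unanswered, namely how the coefficients vary with the weights.

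Okounkov~\cite{Ok03} proposed that multiplicities of this kind should behave like an entropy. He proved that they are log-concave in the classical limit, and conjectured that for $gl(n)$ the function $\log c(\lambda,\mu,\nu)$ is concave in all three weights. Chindris, Derksen and Weyman~\cite{CDW} disproved the conjecture. Outside type $A$ the failure is elementary. For $sp(4)$ one has the well known decomposition
\begin{equation}\label{eqn-sp4}
 V_{(s,s)}\otimes V_{(s,s)}=\bigoplus_{s\geq p\geq q\geq 0}V_{(2p,2q)}\,,
\end{equation}
in which the multiplicities along the root $\eps_1-\eps_2$ read $1,0,1,0,\ldots$\,.

Some exact statements are known. Okounkov~\cite{Ok97} treated restrictions along the standard chains of classical groups. Huh, Matherne, M\'esz\'aros and St.~Dizier~\cite{HMMS} showed that normalised Schur polynomials are Lorentzian in the sense of Br\"and\'en and Huh~\cite{BH}. The substance of this is that each matrix of Kostka numbers $(K_{\lambda,\mu+\eps_i+\eps_j})_{i,j}$ has at most one positive eigenvalue. They also noted that the resulting log-concavity fails for $sp(4)$. Their theorem has been extended to skew Schur functions by Nguyen-Dang~\cite{ND} and by Zhang~\cite{Zh}. In another direction, Speyer~\cite{Sp} has proved the Lam-Postnikov-Pylyavskyy conjecture, which compares Littlewood-Richardson coefficients having the same value of $\lambda+\mu$. We know of no earlier inequality of Hodge index type for symplectic or orthogonal tensor product multiplicities.

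In Section~\ref{sec-form} we attach to each $\Lambda$ an integer $r$, a linear form $T$ and a quadratic form $H$, all built from the multiplicities reached from $\Lambda$ by tensoring twice with $V$. Our main result, Theorem~\ref{thm-main} of Section~\ref{sec-main}, is that
\begin{equation}\label{eqn-intro}
 r\,H(f)\leq T(f)^2\qquad\hbox{for all $f$},
\end{equation}
so that $H$ has at most one positive eigenvalue. In the proof the two copies of $V$ are placed at moving points of the projective line. Their Gaudin Hamiltonians~\cite{Ga} form a Higgs field on a rational surface, the function $f$ supplies parabolic weights, and (\ref{eqn-intro}) becomes the Bogomolov-Gieseker inequality of Mochizuki~\cite{Mo}. The idea of extracting combinatorial inequalities from the parabolic Bogomolov-Gieseker inequality appears, for hyperplane arrangements, in work of Panov~\cite{Pa} and of de Borbon and Panov~\cite{dBP}. The difficulty in our setting is stability, since the Higgs field need not be irreducible. Lemma~\ref{lem-simple} shows that it is always a direct sum of copies of a single irreducible one.

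Section~\ref{sec-explicit} draws explicit consequences. If $a$ and $b\neq\pm a$ each add or remove one box in one of the weights, and $x_+=\max(x,0)$, then for dominant $\Lambda$
\begin{equation}\label{eqn-intro2}
 \big(c(\Lambda+2a)-c(\Lambda)\big)_+\,\big(c(\Lambda+2b)-c(\Lambda)\big)_+\leq c(\Lambda+a+b)^2\,.
\end{equation}
This is Okounkov's inequality with a correction that accommodates (\ref{eqn-sp4}). Our second main result, Theorem~\ref{thm-unimodal}, states that symplectic and orthogonal multiplicities are unimodal, with no internal zeros, along the lines $\lambda+2\Z\eps_i$. For $sp(2n)$ these are the long root strings. The eigenvalue condition of~\cite{HMMS} is recovered as a limiting case of (\ref{eqn-intro}).

In Section~\ref{sec-tableaux} we pass from this local information to our third main result, Theorem~\ref{thm-poincare}. If an oscillating tableau $\kappa^0\to\cdots\to\kappa^N$ with a given start is chosen with probability proportional to the multiplicity of its final shape in a fixed tensor product, then every function $\varphi$ satisfies
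\begin{equation}
 \Var\,\E[\varphi(\kappa^N)\,|\,\kappa^k]\leq\frac kN\,\Var\,\varphi(\kappa^N)\,.
\end{equation}
The constant is independent of the rank and of the weights, and is best possible.

The case $so(2n)$ is complicated by the outer automorphism. It is treated in Section~\ref{sec-so2n}, where the weights being varied are required to have non-zero last part, and where a version for $O(2n)$ is also given. Section~\ref{sec-remarks} records what remains open.

\section{Multiplicities and their quadratic form}
\label{sec-form}

Until Section~\ref{sec-so2n} we take $\g$ to be $gl(n)$, $sp(2n)$ or $so(2n+1)$. We write $\lambda\to\kappa$ if $V_\kappa$ occurs in $V_\lambda\otimes V$. By the Pieri rule this product is multiplicity-free. Its constituents are given by the dominant weights $\kappa=\lambda+\gamma$, where $\gamma$ is a non-zero weight of $V$, together with $\kappa=\lambda$ if $\g=so(2n+1)$ and $\lambda_n>0$. Here $\gamma=\eps_i$ for $gl(n)$ and $\gamma=\pm\eps_i$ otherwise. Let $d(\lambda,\nu)$ be the number of paths $\lambda\to\kappa\to\nu$. The rule shows that
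\begin{equation}\label{eqn-d}
 d(\lambda,\nu)\leq 2\ \ \hbox{for $\nu\neq\lambda$},\qquad d(\lambda,\lambda\pm2\eps_i)\leq1\,.
\end{equation}

Now fix dominant weights $\Lambda=(\lambda^1,\ldots,\lambda^m)$ with $m\geq1$, and put
\begin{equation}
 M=V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^m}\,,\qquad \cV=(M\otimes V\otimes V)^\g\,,\qquad r=\dim\cV\,.
\end{equation}
Let $\Lambda[j,\kappa]$ be the result of replacing $\lambda^j$ by $\kappa$, and let $\Lambda[j,\kappa;k,\kappa']$ be the result of two such replacements.

\begin{Definition}\label{def-H}
A step is a pair $(j,\kappa)$ with $\lambda^j\to\kappa$. For a real function $f$ on the set of steps, with values $f_j(\kappa)$, let
\begin{align}
 T(f)&=\sum_j\ \sum_{\lambda^j\to\kappa\to\nu}f_j(\kappa)\,c(\Lambda[j,\nu])\,;\label{eqn-T}\\
 H(f)&=\sum_{j\neq k}\ \sum_{\kappa,\kappa'}f_j(\kappa)f_k(\kappa')\,c(\Lambda[j,\kappa;k,\kappa'])
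      +\sum_j\sum_\nu q_{j\nu}(f)\,c(\Lambda[j,\nu])\,.\label{eqn-H}
\end{align}
The first sum in (\ref{eqn-H}) is over ordered pairs of steps $(j,\kappa)$, $(k,\kappa')$ with $j\neq k$, the second is over those $\nu$ with $d(\lambda^j,\nu)>0$, and
\begin{equation}\label{eqn-q}
 q_{j\nu}(f)=\frac{2}{d(\lambda^j,\nu)}\Big(\sum_{\lambda^j\to\kappa\to\nu}f_j(\kappa)\Big)^2-\sum_{\lambda^j\to\kappa\to\nu}f_j(\kappa)^2\,.
\end{equation}
\end{Definition}

If there is one intermediate weight $\kappa$ then $q_{j\nu}=f_j(\kappa)^2$, and if there are two, $\kappa$ and $\kappa'$, then $q_{j\nu}=2f_j(\kappa)f_j(\kappa')$. By (\ref{eqn-d}) the only other terms are those with $\nu=\lambda^j$. These do not occur for $gl(n)$, and they constitute the correction needed for the other groups.

\section{Preliminary lemmas and a Hodge index theorem}
\label{sec-main}

Let $(x_\alpha)$ and $(x^\alpha)$ be dual bases of $\g$ for the trace form of $V$, and let $\Omega=\sum_\alpha x_\alpha\otimes x^\alpha$. On $M\otimes V\otimes V$ we denote by $X_j$ the action of $\Omega$ on $V_{\lambda^j}$ and the first $V$, by $Y_j$ its action on $V_{\lambda^j}$ and the second $V$, and by $Z$ its action on $V\otimes V$. These operators commute with $\g$, and so preserve $\cV$. They satisfy
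\begin{equation}\label{eqn-braid}
 [X_j,Y_k]=0\ \ \hbox{for $j\neq k$},\qquad [X_j,Y_j+Z]=[Y_j,X_j+Z]=0\,.
\end{equation}
Let $\cA$ be the unital subalgebra of $\End\cV$ that they generate.

\begin{Lemma}\label{lem-proj}
The projection of $V_\lambda\otimes V$ onto any constituent is a polynomial in $\Omega$. The projection of $V_{\lambda^j}\otimes V\otimes V$ onto any isotypic component is a polynomial in $X_j$, $Y_j$ and $Z$.
\end{Lemma}

\noindent{\bf Proof}:
Let $\rho$ be half the sum of the positive roots, and put $\ell=\lambda+\rho$. The eigenvalue of $\Omega$ on $V_\kappa$ is a fixed non-constant affine function of $|\kappa+\rho|^2-|\ell|^2$. This quantity is $1\pm2\ell_i$ for $\kappa=\lambda\pm\eps_i$, and $0$ for $\kappa=\lambda$. The $\ell_i$ are distinct. They are positive for $sp(2n)$ and $so(2n+1)$, and are at least $1$ when $\kappa=\lambda$ occurs. Hence the eigenvalues are distinct, which proves the first claim.

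The product $V_{\lambda^j}\otimes V\otimes V$ has one irreducible summand for each path $\lambda^j\to\kappa\to\nu$. Applying the first claim twice, we see that these summands are the joint eigenspaces of the commuting operators $X_j$ and $Y_j+Z$. The second claim follows.
\qed

In particular the flip $P$ of $V\otimes V$ is a polynomial in $Z$. So, in the symplectic and orthogonal cases, is the rank one contraction operator $K$ defined by the invariant form.

We next compare $\cA$ with a larger algebra. Let $\Gamma$ be the full general linear, symplectic or orthogonal group of $V$, as appropriate, and put
\begin{equation}
 U=U(\g)^{\otimes m}\,,\qquad \cR=\big(U\otimes\End(V\otimes V)\big)^\Gamma\,.
\end{equation}
Let $\cR_p$ be the part of degree at most $p$ in the Poincar\'e-Birkhoff-Witt filtration of $U$, with $\cR_{-1}=0$. We regard $X_j$, $Y_j$ and $Z$ as elements of $\cR$, and let $\cS$ be the unital subalgebra that they generate. Then $\cR$ acts on $\cV$, and the image of $\cS$ is $\cA$. For a word $w=(j_1,\ldots,j_p)$ put $X_w=X_{j_1}\cdots X_{j_p}$, and define $Y_w$ similarly. Viewing $X_w$ as an element of $U\otimes\End V$, let $t_w\in U^\Gamma\subset\cR$ be its trace over $V$.

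\begin{Lemma}\label{lem-words}
For every $p\geq0$:
\begin{enumerate}
\item[(i)] $\cR_p$ is spanned modulo $\cR_{p-1}$ by products $t_{w_1}\cdots t_{w_k}\,s$ in which $s\in\cS$ and each $w_i$ has length at most $p$;
\item[(ii)] if $w$ has length $p$, then $[t_w,X_j]$ and $[t_w,Y_j]$ lie in $\cS+\cR_{p-1}$, and $[t_w,Z]=0$.
\end{enumerate}
\end{Lemma}

\noindent{\bf Proof}:
Since $\Gamma$ is reductive, taking symbols identifies $\cR_p/\cR_{p-1}$ with the space of $\Gamma$-equivariant homogeneous polynomial maps of degree $p$ from $\g^m$ to $\End(V\otimes V)$. Write a point of $\g^m$ as a sequence of matrices $(\xi_1,\ldots,\xi_m)$, and put $\xi_w=\xi_{j_1}\cdots\xi_{j_p}$. The symbols of $X_w$, $Y_w$ and $t_w$ are $\xi_w\otimes1$, $1\otimes\xi_w$ and $\tr\xi_w$.

By the first fundamental theorem of invariant theory~\cite{We,Pr}, the $\Gamma$-invariant tensors are spanned by complete contractions. In our case a contraction consists of some closed loops and two open strands, which join in pairs the four indices of $\End(V\otimes V)$. In the symplectic and orthogonal cases a matrix traversed backwards is replaced by its adjoint with respect to the form, and the adjoint of $\xi_j$ is $-\xi_j$. Up to sign, each loop therefore gives some $\tr\xi_w$, and the open strands give the symbol of $X_uY_v$, $X_uY_vP$ or $X_uKX_v$. The last of these does not arise for $gl(n)$. All three lie in $\cS$, which proves (i).

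For (ii), we have $[t_w,X_j]=\sum_\alpha[t_w,x_\alpha^{(j)}]\otimes x^\alpha\otimes 1$, where $x_\alpha^{(j)}$ lies in the $j$th factor of $U$. This has degree at most $p$. Up to sign, and omitting the final factor $1$, its symbol is
\begin{equation}
 \sum_u\sum_\alpha\tr\big([x_\alpha,\xi_j]\,\xi_u\big)\,x^\alpha=\sum_u{\rm pr}\big([\xi_j,\xi_u]\big)\,.
\end{equation}
Here there is one word $u$ for each occurrence of $j$ in $w$, obtained by reading the other letters cyclically, and ${\rm pr}:\End V\to\g$ is the orthogonal projection for the trace form. For $gl(n)$ this projection is the identity. Otherwise it sends a matrix to half the difference between it and its adjoint, and the adjoint of a word in the $\xi_i$ is the reversed word up to sign. The symbol is thus that of a linear combination of elements $X_v$, as required. The same argument applies to $Y_j$, and $t_w$ clearly commutes with $Z$.
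\qed

The traces $t_w$ need not act as elements of $\cA$, and $\cV$ need not be an irreducible $\cA$-module. The following lemma takes the place of irreducibility.

\begin{Lemma}\label{lem-simple}
If $r>0$ then $\cA$ is simple. Thus $\cV$ is a direct sum of copies of one irreducible $\cA$-module $\cW$.
\end{Lemma}

\noindent{\bf Proof}:
We first check that $\cR\to\End\cV$ is surjective. The $U$-module $M$ is irreducible, so $U\otimes\End(V\otimes V)$ maps onto $\End(M\otimes V\otimes V)$. By complete reducibility the map remains surjective on $\g$-invariants. These coincide with the $\Gamma$-invariants, because $GL(n)$ and $Sp(2n)$ are connected and $-1\in O(2n+1)$ acts trivially. Finally, every endomorphism of $\cV$ extends to a $\g$-endomorphism of $M\otimes V\otimes V$.

The generators of $\cA$ are self-adjoint for a Hermitian product invariant under the compact real form acting on each factor. Hence $\cA$ is semisimple. Let $e$ be a central idempotent of $\cA$, and let $\cC\subset\cR$ be the subalgebra of elements whose action on $\cV$ commutes with $e$. It contains $\cS$. We show by induction on $p$ that it contains $\cR_p$.

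Suppose that $\cR_{p-1}\subset\cC$, and let $w$ have length $p$. By Lemma~\ref{lem-words}(ii) the derivation $[t_w,\cdot\,]$ takes the generators of $\cS$ into $\cC$, and so takes all of $\cS$ into $\cC$. Since $e$ is in the image of $\cS$, we obtain $[[t_w,e],e]=0$ on $\cV$. Any idempotent satisfies $[[[t,e],e],e]=[t,e]$ for all $t$. Therefore $[t_w,e]=0$, that is $t_w\in\cC$. Shorter traces lie in $\cR_{p-1}$, so Lemma~\ref{lem-words}(i) gives $\cR_p\subset\cC$.

It follows that $e$ commutes with all of $\End\cV$, whence $e=0$ or $e=1$.
\qed

We now recall the geometric input. Let $S$ be a smooth connected complex projective surface, $L$ an ample divisor, and $D=\sum_aD_a$ a simple normal crossing divisor. A parabolic Higgs bundle consists of the following data:
\begin{itemize}
\item a vector bundle $\cE$ on $S$;
\item for each $a$, an increasing filtration of $\cE|_{D_a}$ by subbundles, indexed by real weights in $(-\frac12,\frac12]$;
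\item a map $\theta:\cE\to\cE\otimes\Omega^1_S(\log D)$ with $\theta\wedge\theta=0$, whose restriction to each $D_a$ preserves the filtration.
\end{itemize}
A saturated subsheaf $\cF$ inherits filtrations, and $\hbox{par-}c_1(\cF)=c_1(\cF)-\sum_a{\rm wt}_a(\cF)D_a$, where ${\rm wt}_a(\cF)$ is the sum of its ${\rm rank}\,\cF$ weights at the generic point of $D_a$. Its slope is $\hbox{par-}c_1(\cF)\cdot L/{\rm rank}\,\cF$. The bundle is stable if every proper non-zero $\theta$-invariant saturated subsheaf has smaller slope than $\cE$.

\begin{Theorem}[Mochizuki {\cite[Theorem 1.7]{Mo}}]\label{thm-BG}
Every stable parabolic Higgs bundle satisfies
\[
 \int_S\hbox{\rm par-ch}_2(\cE)\leq\frac{1}{2\,{\rm rank}\,\cE}\int_S\hbox{\rm par-}c_1(\cE)^2\,.
\]
\end{Theorem}

We need this only for trivial bundles with constant filtrations.

\begin{Lemma}\label{lem-BG}
Let $\cW\neq0$ be a finite dimensional vector space, and let $\theta\in\End\cW\otimes H^0(S,\Omega^1_S(\log D))$ satisfy $\theta\wedge\theta=0$. Suppose that the residues of $\theta$ act irreducibly on $\cW$. Let $\Phi_a\in\End\cW$ be diagonalisable with real eigenvalues, and suppose that:
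\begin{enumerate}
\item[(i)] $\Phi_a$ and $\Phi_b$ commute whenever $D_a$ meets $D_b$;
\item[(ii)] the section $[\Phi_a,\theta]$ of $\End\cW\otimes\Omega^1_S(\log D)$ vanishes along $D_a$.
\end{enumerate}
Then
\begin{equation}\label{eqn-BG}
 \dim\cW\ \sum_{a,b}(D_a\cdot D_b)\,\tr(\Phi_a\Phi_b)\leq\Big(\sum_a\tr(\Phi_a)\,D_a\Big)^2\,.
\end{equation}
\end{Lemma}

\noindent{\bf Proof}:
Take $\cE=\cW\otimes\cO_S$ and a small $\eta>0$. Filter $\cE|_{D_a}$ by sums of eigenspaces of $\eta\Phi_a$, using the eigenvalues as weights. By (ii) this is a parabolic Higgs bundle.

Let $\cF$ be a $\theta$-invariant saturated subsheaf of rank $k$, with $0<k<\dim\cW$. The map $\det\cF\to\bigwedge^k\cW\otimes\cO_S$ is non-zero, so $-c_1(\cF)$ is effective and $c_1(\cF)\cdot L\leq0$. If equality held, then $\det\cF$ would be trivial and the Pl\"ucker coordinates of $\cF$ would be constant. Then $\cF=\cW'\otimes\cO_S$ for a subspace $\cW'$ invariant under all the residues, contrary to hypothesis. Thus $c_1(\cF)\cdot L\leq-1$. The weights alter the slopes of $\cF$ and $\cE$ by $O(\eta)$, uniformly in $\cF$, so $\cE$ is stable for small $\eta$.

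The bundle $\cE$ and all the graded pieces of its filtrations are trivial. At a point of $D_a\cap D_b$ the bigraded pieces are, by (i), the joint eigenspaces of $\Phi_a$ and $\Phi_b$. The definitions of the parabolic Chern classes~\cite[Chapter 3]{Mo} therefore reduce to
\[
 \hbox{par-}c_1(\cE)=-\eta\sum_a\tr(\Phi_a)D_a\,,\qquad
 \int_S\hbox{par-ch}_2(\cE)=\frac{\eta^2}2\sum_{a,b}(D_a\cdot D_b)\tr(\Phi_a\Phi_b)\,,
\]
and Theorem~\ref{thm-BG} gives (\ref{eqn-BG}).
\qed

These lemmas combine to give our main result.

\begin{Theorem}[Hodge index inequality]\label{thm-main}
Let $\g$ be $gl(n)$, $sp(2n)$ or $so(2n+1)$, and let $\Lambda$ be any sequence of dominant integral weights. Then every real function $f$ on the steps satisfies
\begin{equation}\label{eqn-main}
 r\,H(f)\leq T(f)^2\,.
\end{equation}
In particular $H$ has at most one positive eigenvalue.
\end{Theorem}

\noindent{\bf Proof}:
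Every multiplicity in Definition~\ref{def-H} is the dimension of a subspace of $\cV$. If $r=0$ then $H$ and $T$ vanish, so we assume that $r>0$.

\medskip\noindent{\bf The surface.}
Choose distinct $p_1,\ldots,p_m\in\C$. Let $S$ be the blow-up of $\PP^1\times\PP^1$, with coordinates $(z_1,z_2)$, at the points $(p_j,p_j)$. Let $E_j$ be the exceptional curves, and let $A_j$, $B_j$ and $\Delta$ be the strict transforms of $z_1=p_j$, $z_2=p_j$ and $z_1=z_2$. The union $D$ of all these curves has simple normal crossings. Among the $A_j$, $B_j$ and $E_j$ the non-zero intersection numbers are
\begin{equation}\label{eqn-int}
 A_j^2=B_j^2=E_j^2=-1\,,\quad A_j\cdot E_j=B_j\cdot E_j=1\,,\quad A_j\cdot B_k=1\ \ (j\neq k)\,.
\end{equation}
The classes $A=A_j+E_j$ and $B=B_j+E_j$ are those of the two rulings. They are independent of $j$, and $(A+B)^2=2$.

\medskip\noindent{\bf The Higgs field.}
Let $C$ be the scalar by which $\sum_\alpha x^\alpha x_\alpha$ acts on $V$. Since $\g$ annihilates $\cV$, we have $\sum_jX_j+Z+C=\sum_jY_j+Z+C=0$ on $\cV$. The $\cA$-valued form
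\begin{align}
 \theta={}&\sum_j\big(X_j\dlog(z_1-p_j)+Y_j\dlog(z_2-p_j)\big)+Z\dlog(z_1-z_2)\nonumber\\
        &+C\dlog\big((z_1-p_1)(z_2-p_1)\big)
\end{align}
consequently has no pole along $z_1=\infty$ or $z_2=\infty$, and has logarithmic poles along $D$. Writing $u_j=z_1-p_j$ and $v_j=z_2-p_j$, the relations (\ref{eqn-braid}) give
\[
 \theta\wedge\theta=\sum_j[X_j,Y_j]\Big(\frac1{u_jv_j}-\frac1{u_j(v_j-u_j)}+\frac1{v_j(v_j-u_j)}\Big)dz_1\wedge dz_2=0\,.
\]
The residues along $A_j$, $B_j$ and $\Delta$ differ from $X_j$, $Y_j$ and $Z$ by scalars. They therefore act irreducibly on the module $\cW$ of Lemma~\ref{lem-simple}.

\medskip\noindent{\bf The weights.}
Let $\bar f_j(\nu)$ be the mean of $f_j(\kappa)$ over the paths $\lambda^j\to\kappa\to\nu$. We attach operators to the components of $D$ as follows:
\[
\begin{array}{|l|l|l|l|}
\hline
\hbox{curve}&\hbox{operator}&\hbox{tensor factors}&\hbox{eigenvalue}\\
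\hline
A_j&F_j&V_{\lambda^j}\hbox{ and the first }V&f_j(\kappa)\hbox{ on }V_\kappa\\
B_j&F'_j&V_{\lambda^j}\hbox{ and the second }V&f_j(\kappa)\hbox{ on }V_\kappa\\
E_j&G_j&V_{\lambda^j}\hbox{ and both copies of }V&2\bar f_j(\nu)\hbox{ on each copy of }V_\nu\\
\Delta&0&&\\
\hline
\end{array}
\]
By Lemma~\ref{lem-proj} all of them lie in $\cA$. The operator $F_j$ commutes with $F'_k$ for $j\neq k$, since they act on different factors. The operator $G_j$ commutes with every $\g$-endomorphism of $V_{\lambda^j}\otimes V\otimes V$, including $F_j$ and $F'_j$. Thus condition (i) of Lemma~\ref{lem-BG} holds.

It suffices to check condition (ii) at the generic point of each curve. Along $A_j$ the form $dz_1=u_j\dlog u_j$ vanishes as a section of $\Omega^1_S(\log D)$. Apart from scalars, the restriction of $\theta$ to $A_j$ therefore involves only $X_j$, $Y_j+Z$, and the $Y_k$ with $k\neq j$. Each of these commutes with $F_j$. The case of $B_j$ is symmetrical. Near a generic point of $E_j$ we may use coordinates $u=u_j$ and $y=v_j/u_j$, in which $E_j$ is given by $u=0$. Both $dz_1=u\dlog u$ and $dz_2=u(y\dlog u+dy)$ vanish along $E_j$. The restriction of $\theta$ then involves only $X_j$, $Y_j$, $Z$ and scalars, and these commute with $G_j$.

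\medskip\noindent{\bf The inequality.}
Lemma~\ref{lem-BG} now applies to $\cW$. If $\cV$ is the sum of $k$ copies of $\cW$, then replacing $\cW$ by $\cV$ multiplies both sides of (\ref{eqn-BG}) by $k^2$. We may thus take all traces on $\cV$.

We have $\tr F'_j=\tr F_j$, $\tr G_j=2\tr F_j$ and $\sum_j\tr F_j=T(f)$. The right hand side of (\ref{eqn-BG}) is therefore $T(f)^2(A+B)^2=2T(f)^2$. By (\ref{eqn-int}) the left hand side is $r$ times
\begin{equation}\label{eqn-traces}
 2\sum_{j\neq k}\tr(F_jF'_k)+\sum_j\tr\big(2G_j(F_j+F'_j)-G_j^2-F_j^2-{F'_j}^2\big)\,.
\end{equation}
The first sum here equals the first sum of (\ref{eqn-H}). Writing $d=d(\lambda^j,\nu)$, the $j$th term of the second sum is
\[
 \sum_\nu c(\Lambda[j,\nu])\Big(8d\,\bar f_j(\nu)^2-4d\,\bar f_j(\nu)^2-2\!\sum_{\lambda^j\to\kappa\to\nu}\!f_j(\kappa)^2\Big)
 =2\sum_\nu q_{j\nu}(f)\,c(\Lambda[j,\nu])\,.
\]
Hence (\ref{eqn-traces}) equals $2H(f)$, which proves (\ref{eqn-main}). In particular $H\leq0$ on the kernel of $T$, so $H$ is not positive definite on any plane.
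\qed

\section{Explicit inequalities for neighbouring multiplicities}
\label{sec-explicit}

We regard $\Lambda$ as a point of $(\R^n)^m$, and identify the step $(j,\kappa)$ with the vector having $\kappa-\lambda^j$ in position $j$ and zeros elsewhere. A move is a vector of the form $\pm\eps_i$ in one position, with the sign $+$ in the case of $gl(n)$. A move $a$ is a step precisely when $\Lambda+a$ is dominant.

\begin{Lemma}\label{lem-plane}
Let $a$ and $b$ be distinct moves that are steps. Let $f$ take the values $x$ and $y$ on them and vanish elsewhere. Then
\begin{equation}\label{eqn-plane}
 H(f)\geq\big(c(\Lambda+2a)-c(\Lambda)\big)x^2+\big(c(\Lambda+2b)-c(\Lambda)\big)y^2+Q\,,
\end{equation}
where $Q=2c(\Lambda+a+b)\,xy$ if $b\neq-a$, and $Q=2c(\Lambda)(x+y)^2/d(\lambda^j,\lambda^j)$ if $b=-a$ lies in position $j$.
\end{Lemma}

\noindent{\bf Proof}:
By (\ref{eqn-d}), the terms of (\ref{eqn-H}) belonging to $\Lambda+2a$ and $\Lambda+2b$ contribute $c(\Lambda+2a)x^2+c(\Lambda+2b)y^2$. If $b\neq-a$, then those belonging to $\Lambda+a+b$ contribute $Q$, and those belonging to $\Lambda$ contribute at least $-c(\Lambda)(x^2+y^2)$. If $b=-a$, the term belonging to $\Lambda$ is $Q-c(\Lambda)(x^2+y^2)$. In each remaining $q_{j\nu}$ we have $d(\lambda^j,\nu)\leq2$, and at most one value of $f$ is non-zero. Such a term is non-negative.
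\qed

\begin{Corollary}\label{cor-root}
For all dominant $\Lambda$ and all moves $a$ and $b\neq\pm a$,
\[
 \big(c(\Lambda+2a)-c(\Lambda)\big)_+\,\big(c(\Lambda+2b)-c(\Lambda)\big)_+\leq c(\Lambda+a+b)^2\,.
\]
\end{Corollary}

\noindent{\bf Proof}:
If this failed, then $\Lambda+2a$ and $\Lambda+2b$ would be dominant, so $a$ and $b$ would be steps. The right hand side of (\ref{eqn-plane}) would be positive definite, contradicting Theorem~\ref{thm-main}.
\qed

For $gl(n)$ the action of the centre forces $c(\Lambda)=0$ whenever $c(\Lambda+2a)\neq0$. In that case the corollary is Okounkov's inequality itself, in the directions $a-b$. For the other groups we may also take $b=-a$, and this gives information along a whole line.

\begin{Theorem}\label{thm-unimodal}
Let $\g$ be $sp(2n)$ or $so(2n+1)$, let $W$ be any tensor product of irreducible representations, and put $c(\nu)=\dim(V_\nu\otimes W)^\g$. For every dominant integral $\lambda$ and every $i$, the non-zero terms of the sequence
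\[
 \big(\,c(\lambda+2k\eps_i)\,\big)_{k\in\Z}
\]
are consecutive. They first increase strictly, then remain constant, and then decrease strictly, where any of the three stages may be absent.
\end{Theorem}

\noindent{\bf Proof}:
Write $\eps=\eps_i$ and $c_N(\nu)=\dim(V_\nu\otimes V^{\otimes N}\otimes W)^\g$. Theorem~\ref{thm-main} applies to each $c_N$, and $c_{N+1}(\kappa)=\sum_{\kappa\to\nu}c_N(\nu)$.

Suppose that $c(\mu)>0$ and $c(\mu+2\eps)=0$, and that $\mu+2k\eps$ is dominant for some $k\geq2$. We show by induction that
\begin{equation}\label{eqn-gap}
 c_N\big(\mu+(N+2)\eps\big)=0\qquad\hbox{for $0\leq N\leq2k-2$}\,.
\end{equation}
This holds for $N=0$. Assume it for some $N<2k-2$, and put $\nu=\mu+(N+2)\eps$. The path $\nu-2\eps\to\nu-3\eps\to\cdots\to\mu$ has length $N$, so $c_N(\nu-2\eps)>0$. Take $\Lambda$ to consist of $\nu$ followed by the highest weights of the factors of $V^{\otimes N}\otimes W$. Let $f_1(\nu-\eps)=1$ and $f_1(\nu+\eps)=y$, with all other values zero. Since $c_N(\nu)=0$, Lemma~\ref{lem-plane} gives $H(f)\geq c_N(\nu-2\eps)>0$, and in particular $r>0$. By Theorem~\ref{thm-main},
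\[
 T(f)=c_{N+1}(\nu-\eps)+y\,c_{N+1}(\nu+\eps)
\]
is non-zero for every real $y$. Hence $c_{N+1}(\nu+\eps)=0$, completing the induction. As $V\otimes V$ contains the trivial representation, (\ref{eqn-gap}) gives $c(\mu+2k\eps)\leq c_{2k-2}(\mu+2k\eps)=0$. The non-zero terms are therefore consecutive.

Now let $c_-,c_0,c_+$ be three consecutive non-zero terms. If $c_-\geq c_0$ and $c_+\geq c_0$, with at least one inequality strict, then the right hand side of (\ref{eqn-plane}) with $b=-a$ is positive definite. This is impossible. Thus a decrease can be followed only by a decrease, and an equality only by an equality or a decrease.
\qed

Away from the walls of the dominant chamber there is a version with no correction term, covering all directions at once.

\begin{Corollary}\label{cor-cov}
Let $J$ be a non-empty set of positions. Suppose that $r>0$, and that $\lambda^j\to\lambda^j+\gamma\to\lambda^j+\gamma+\gamma'$ for all $j\in J$ and all weights $\gamma,\gamma'$ of $V$. Choose an ordered pair $(a,b)$ of steps in positions from $J$, with probability proportional to $c(\Lambda+a+b)$. Then every linear function $h$ on $(\R^n)^m$ satisfies
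\[
 \Cov\big(h(a),h(b)\big)\leq0\,.
\]
\end{Corollary}

\noindent{\bf Proof}:
Let $f$ equal $h$ on the steps in positions from $J$, and $0$ on the others. Suppose that $\nu=\lambda^j+\sigma$. The map $a\mapsto\sigma-a$ permutes the $d=d(\lambda^j,\nu)$ first steps of the paths to $\nu$. Summing over these steps gives $\sum h(a)=d\,h(\sigma)/2$, and so $q_{j\nu}(f)=\sum h(a)h(\sigma-a)$. Hence $H(f)=\sum_{a,b}h(a)h(b)\,c(\Lambda+a+b)$. Moreover $\sum_{a,b}c(\Lambda+a+b)=|J|^2r$ and $\sum_{a,b}h(a)\,c(\Lambda+a+b)=|J|\,T(f)$. Thus (\ref{eqn-main}) states that $\E[h(a)h(b)]\leq(\E\,h(a))^2$.
\qed

To see the connection with Okounkov's conjecture, imagine that $\log c$ were a quadratic function with small Hessian $\Psi$. To first order in $\Psi$ the covariance matrix of $a$ with $b$ would be $\Sigma\Psi\Sigma$, where $\Sigma$ is the covariance matrix of a single step. The corollary is in this sense a discrete form of the condition $\Psi\leq0$.

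Weight multiplicities arise as a limiting case. For a single character they count the semistandard, symplectic or orthogonal tableaux described in~\cite{HK}.

\begin{Corollary}\label{cor-wts}
Let $K(\mu)$ be the multiplicity of the weight $\mu$ in a tensor product $W$ of irreducible representations. Fix a weight $\mu$ of $W\otimes V\otimes V$, and choose a pair $(\gamma,\gamma')$ of weights of $V$ with probability proportional to $K(\mu-\gamma-\gamma')$. Then $\Cov(h(\gamma),h(\gamma'))\leq0$ for every linear function $h$.
\end{Corollary}

\noindent{\bf Proof}:
For $\lambda$ sufficiently far from the walls, Weyl's character formula shows that the multiplicity of $V_{\lambda+\mu}$ in $V_{\lambda+\gamma+\gamma'}\otimes W$ is $K(\mu-\gamma-\gamma')$. Apply Corollary~\ref{cor-cov} to $V_\lambda\otimes W\otimes V_{\lambda+\mu}^*$ with $J=\{1\}$.
\qed

For $gl(n)$ every function on the weights of $V$ is linear. Taking $W=V_\lambda^*$, we recover the result of~\cite{HMMS} that $(K_{\lambda,\mu+\eps_i+\eps_j})_{i,j}$ has at most one positive eigenvalue.

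\section{Oscillating tableaux and a Poincar\'e inequality}
\label{sec-tableaux}

Let $W$ again be a tensor product of irreducible representations, with $c(\nu)=\dim(V_\nu\otimes W)^\g$ and $c_N(\nu)=\dim(V_\nu\otimes V^{\otimes N}\otimes W)^\g$.

\begin{Definition}\label{def-osc}
An oscillating tableau of length $N$ starting at $\lambda$ is a sequence $\lambda=\kappa^0\to\kappa^1\to\cdots\to\kappa^N$. If $c_N(\lambda)>0$, we give it the probability $c(\kappa^N)/c_N(\lambda)$.
\end{Definition}

For $gl(n)$ these sequences are standard skew tableaux, and for $sp(2n)$ they are the usual up-down tableaux with at most $n$ rows. In all cases the coordinates of $\kappa^k+\rho$ trace out $n$ non-intersecting lattice paths, which stay above a wall in the symplectic and odd orthogonal cases.

\begin{Theorem}\label{thm-poincare}
For every real function $\varphi$ of the final shape and all $0\leq k\leq N$, with $N\geq1$,
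\begin{equation}\label{eqn-DKS}
 \Var\,\E[\varphi(\kappa^N)\,|\,\kappa^k]\leq\frac kN\,\Var\,\varphi(\kappa^N)\,.
\end{equation}
In particular,
\begin{equation}\label{eqn-poincare}
 \Var\,\varphi(\kappa^N)\leq N\ \E\,\Var[\varphi(\kappa^N)\,|\,\kappa^{N-1}]\,.
\end{equation}
\end{Theorem}

\noindent{\bf Proof}:
Take first $N=2$ and $k=1$. Apply Theorem~\ref{thm-main} to $V_\lambda\otimes W$, with $f$ supported in the first position, so that $f$ is a function of $\kappa^1$. Given $\kappa^2$, the shape $\kappa^1$ is uniformly distributed among the intermediate weights. Definition~\ref{def-H} therefore gives
\[
 T(f)=r\,\E f\,,\qquad H(f)=r\,\big(2\,\E(\E[f\,|\,\kappa^2]^2)-\E f^2\big)\,.
\]
Thus (\ref{eqn-main}) says that conditional expectation, from the mean zero functions of $\kappa^1$ to those of $\kappa^2$, has $L^2$ norm at most $1/\sqrt2$. Its adjoint is conditional expectation in the other direction, and has the same norm. This is the required statement.

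For general $N$ the sequence $(\kappa^k)$ is a Markov chain, so $\varphi_k=\E[\varphi(\kappa^N)\,|\,\kappa^k]$ is a martingale. Put $\delta_k=\E(\varphi_k-\varphi_{k-1})^2$, so that $\Var\varphi_k=\delta_1+\cdots+\delta_k$. Let $1\leq k<N$. Given $\kappa^{k-1}$, the path $\kappa^{k-1}\to\kappa^k\to\kappa^{k+1}$ has probability proportional to $c_{N-k-1}(\kappa^{k+1})$. The case already proved, applied to $V^{\otimes(N-k-1)}\otimes W$, gives
\[
 \Var[\varphi_k\,|\,\kappa^{k-1}]\leq\tfrac12\Var[\varphi_{k+1}\,|\,\kappa^{k-1}]\,.
\]
Taking expectations, we find that $\delta_k\leq\frac12(\delta_k+\delta_{k+1})$. Hence $\delta_1\leq\cdots\leq\delta_N$, which implies (\ref{eqn-DKS}). It also implies that $\Var\varphi_N\leq N\delta_N$, which is (\ref{eqn-poincare}).
\qed

For partial sums of independent identically distributed variables, (\ref{eqn-DKS}) is the inequality of Dembo, Kagan and Shepp~\cite{DKS}. The theorem says that their constant is unaffected by confining the walk to the dominant chamber and weighting its end point by a tensor product multiplicity. The passage from two steps to $N$ steps follows the pattern of the local-to-global arguments used for matroids, as in~\cite{CGM}.

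By (\ref{eqn-poincare}), the Markov chain that resamples $\kappa^{N-1}$ given $\kappa^N$, and then $\kappa^N$ given $\kappa^{N-1}$, has spectral gap at least $1/N$. In particular it is irreducible. So, whatever holes the support of $c$ may have, the constituents $V_\nu$ of $V_\lambda\otimes V^{\otimes N}$ with $c(\nu)>0$ are always connected to one another through common predecessors.

As an illustration take $\g=sp(4)$, $W=V_{(3,3)}\otimes V_{(3,3)}$, $\lambda=(4,2)$ and $N=2$. By (\ref{eqn-sp4}) there are eight tableaux of non-zero probability, all equally likely:
\[
\begin{array}{|c|c|c|c|c|}
\hline
\kappa^1&(5,2)&(3,2)&(4,3)&(4,1)\\
\hline
\kappa^2&(4,2),\ (6,2)&(4,2),\ (2,2)&(4,2),\ (4,4)&(4,2),\ (4,0)\\
\hline
\end{array}
\]
If $f(\kappa^1)$ has mean zero, then $\E[f\,|\,\kappa^2]$ vanishes on the four tableaux that return to $(4,2)$ and equals $f(\kappa^1)$ on the other four. Its variance is exactly half that of $f$. Thus (\ref{eqn-main}) is an equality for all such $f$, although the multiplicities at $(6,2)$, $(5,3)$ and $(4,4)$ are $1$, $0$ and $1$.

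The same family shows that the constant in (\ref{eqn-DKS}) is attained. Let $N$ be even and $s$ large, and take $\lambda\in2\Z^2$ deep inside the triangle $2s\geq\lambda_1\geq\lambda_2\geq0$. The tableau is then a simple random walk conditioned to end in $2\Z^2$. Its law is unchanged if we permute the steps or reverse the sign of any one of them. For $\varphi(\nu)=\nu_1$ it follows that $\varphi_k=\kappa^k_1$ and that all the $\delta_k$ are equal.

\section{Multiplicities for $so(2n)$ and $O(2n)$}
\label{sec-so2n}

Now let $\g=so(2n)$ with $n\geq2$. Here $\lambda\to\kappa$ precisely when $\kappa=\lambda\pm\eps_i$ is dominant, and Definition~\ref{def-H} and (\ref{eqn-d}) are unchanged. A reflection $\sigma\in O(2n)$ induces the automorphism of $\g$ that changes the sign of $\lambda_n$. If $\lambda_n=0$ then $V_\lambda$ extends to $O(2n)$ in two ways, which differ by the determinant.

\begin{Theorem}\label{thm-so2n}
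The inequality $r\,H(f)\leq T(f)^2$ holds in each of the following cases:
\begin{enumerate}
\item[(i)] $\g=so(2n)$, and $f$ is supported in positions $j$ with $\lambda^j_n\neq0$;
\item[(ii)] $\lambda^j_n=0$ for all $j$, each $V_{\lambda^j}$ is extended to $O(2n)$, and constituents and invariants are taken throughout with respect to $O(2n)$.
\end{enumerate}
\end{Theorem}

\noindent{\bf Proof}:
Take $\Gamma=O(2n)$. The operator $Z$ has distinct eigenvalues on the traceless symmetric, alternating and trivial parts of $V\otimes V$. Hence $P$ and $K$ are polynomials in $Z$, and Lemma~\ref{lem-words} holds as before. Only two other points of Section~\ref{sec-main} need attention: the surjectivity of $\cR\to\End\cV$, and Lemma~\ref{lem-proj} for the positions that support $f$.

\medskip\noindent{\bf Case (i).}
We may assume that some $\lambda^j_n\neq0$. Then $M$ and its twist by $\sigma$ are non-isomorphic irreducible $U$-modules. Let $\pi$ be the action of $U\otimes\End(V\otimes V)$ on $M\otimes V\otimes V$. By the density theorem the map $u\mapsto(\pi(u),\pi(\sigma u))$ is onto two copies of $\End(M\otimes V\otimes V)$, and it remains surjective on $\g$-invariants. Given a $\g$-endomorphism $\beta$, choose a $\g$-invariant $u$ with image $(\beta,0)$. Then $u+\sigma u$ lies in $\cR$ and acts as $\beta$. This proves surjectivity.

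For any dominant weight, with $\ell$ as in Lemma~\ref{lem-proj}, we have $\ell_1>\cdots>\ell_{n-1}>|\ell_n|$, and $\ell_n$ is the last part of the weight. The numbers $1\pm2\ell_i$ are thus distinct unless that part is zero. Let $\lambda=\lambda^j$ have $\lambda_n\neq0$. Then each projection $\Pi_\kappa$ of $V_\lambda\otimes V$ is a polynomial in $X_j$. The operators $X_j$ and $Y_j+Z$ separate all the paths $\lambda\to\kappa\to\nu$, with one exception. If $\lambda_n=\pm1$ and $\kappa=\lambda\mp\eps_n$, they do not separate $\nu=\lambda$ from $\nu=\lambda\mp2\eps_n$.

To separate these, note that the image of $K$ in $V_\lambda\otimes V\otimes V$ is a copy of $V_\lambda$. Hence $\Pi_\kappa K\Pi_\kappa$ is a multiple of the projection onto the summand $\lambda\to\kappa\to\lambda$. The multiple is non-zero, because the partial trace of $K$ over the second $V$ is the identity, so that $\tr(\Pi_\kappa K)=\dim V_\kappa$. This supplies the missing projection.

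\medskip\noindent{\bf Case (ii).}
The surjection $U\to\End M$ is now $O(2n)$-equivariant, and taking invariants shows that $\cR\to\End\cV$ is surjective. For a weight with last part zero, the only two constituents that share an eigenvalue of $\Omega$ are those obtained by adding $\pm\eps_n$. Together they form one irreducible representation of $O(2n)$. Consequently $X_j$ separates the first steps. If $\kappa$ is the combined constituent, then it is induced from $SO(2n)$, and the only two constituents of its product with $V$ that share an eigenvalue are $V_\lambda$ and $V_\lambda\otimes\det$. These are separated by $\Pi_\kappa K\Pi_\kappa$, as in case (i).

\medskip
In both cases the proofs of Lemma~\ref{lem-simple} and Theorem~\ref{thm-main} now apply without change.
\qed

The arguments of Sections~\ref{sec-explicit} and~\ref{sec-tableaux} carry over to $so(2n)$ whenever they vary only weights with non-zero last part. Thus Corollaries~\ref{cor-root} and~\ref{cor-cov} hold if $\lambda^j_n\neq0$ in the positions concerned, and Corollary~\ref{cor-wts} holds without restriction. Theorems~\ref{thm-unimodal} and~\ref{thm-poincare} hold for all spin weights $\lambda$. For other $\lambda$, the first holds if $i<n$ and $\lambda_n\neq0$, and the second holds if $|\lambda_n|\geq N-1$.

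\section{Closing remarks}
\label{sec-remarks}

Okounkov~\cite{Ok03} observed that log-concavity is destroyed by direct sums, so that any explanation of it must rest on some kind of irreducibility. In the classical limit this is the irreducibility of an algebraic variety. In Theorem~\ref{thm-main} it is the simplicity of the algebra $\cA$.

Our proof of that simplicity depends on the first fundamental theorem for the defining representation, and we have no substitute for the exceptional Lie algebras. For $so(2n)$ we have not proved the inequality when a weight with $\lambda_n=0$ is varied. If all the weights have this property, then $\cV$ splits into the two eigenspaces of $\sigma$. Theorem~\ref{thm-so2n}(ii) controls each of them separately, but not their sum.

It is also natural to ask whether the sequences of Theorem~\ref{thm-unimodal} are log-concave for $sp(2n)$, and whether the correction in Corollary~\ref{cor-root} can be dropped along the long roots of the orthogonal algebras. Neither statement is proved here. Finally, the factorial characters of Hamel and King~\cite{HK} deform the numbers of tableaux in Corollary~\ref{cor-wts} by a sequence of parameters. We do not know whether that corollary remains true for non-negative values of those parameters.

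\end{document}
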